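\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}

\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[On the ACC conjecture]{On the ACC conjecture\\ and terminal singularities}
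\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We reduce Shokurov's ACC conjecture for minimal log discrepancies to terminal pairs with coefficients in a finite set. For coefficient sets with rational closure, we reduce it to terminal varieties without boundary.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Shokurov conjectured that the minimal log discrepancies of log canonical pairs of fixed dimension satisfy the ascending chain condition (ACC), provided that the coefficients of the boundaries lie in a set satisfying the descending chain condition (DCC) \cite{Sho88,Sho04}. Terminal singularities are usually regarded as the first and most accessible case. We prove that this case, taken in all dimensions, already implies the general one.

\begin{thmA}\label{thm:A}
Suppose that in each dimension the minimal log discrepancies of terminal varieties satisfy the ACC.

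Then the ACC conjecture holds in each dimension for log canonical pairs with coefficients in any DCC set $\Gamma\subseteq[0,1]$ whose closure is contained in $\Q$.
\end{thmA}

The hypothesis involves no boundary divisors. The conclusion covers finite sets of rational numbers, standard and hyperstandard coefficients, and sets which accumulate at arbitrary rational numbers.

We use the following notation. For $n\geq1$ and $\Gamma\subseteq[0,1]$, let $\M(n,\Gamma)$ be the set of numbers $\mld(x,X,\Delta)$, where $(X,\Delta)$ is a log canonical pair of dimension $n$ whose non-zero coefficients lie in $\Gamma$, and $x\in X$ is a closed point. Let $\T(n,\Gamma)\subseteq\M(n,\Gamma)$ be the subset coming from $\Q$-factorial terminal pairs, and put $\T(n):=\T(n,\emptyset)$. The ACC conjecture says that $\M(n,\Gamma)$ satisfies the ACC whenever $\Gamma$ satisfies the DCC.

For arbitrary real coefficients we keep a boundary, but its coefficients lie in a fixed finite set.

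\begin{thmA}\label{thm:B}
The following statements are equivalent:
\begin{enumerate}
\item[(i)] $\M(n,\Gamma)$ satisfies the ACC for every $n$ and every DCC set $\Gamma\subseteq[0,1]$,
\item[(ii)] $\T(N,\Phi)$ satisfies the ACC for every $N$ and every finite set $\Phi\subseteq(0,\frac12)$.
\end{enumerate}
\end{thmA}

For the set $\mathcal S:=\{1-\frac1q\mid q\in\Z_{>0}\}\cup\{1\}$ of standard coefficients, two extra dimensions are enough.

\begin{thmA}\label{thm:C}
If $\T(n+2)$ satisfies the ACC, then so does $\M(n,\mathcal S)$.
\end{thmA}

The main motivation for the conjecture is the termination of flips. Combining our results with \cite{Sho04} and with the lower semicontinuity of minimal log discrepancies, proved recently in \cite{Lan26}, gives the following.

\begin{corA}\label{cor:D}
Let $(X,\Delta)$ be a projective log canonical pair.
\begin{enumerate}
\item[(i)] If $\Delta$ is a $\Q$-divisor and $\T(N)$ satisfies the ACC for every $N$, then every sequence of $(K_X+\Delta)$-flips terminates.
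\item[(ii)] If $\T(N,\Phi)$ satisfies the ACC for every $N$ and every finite set $\Phi\subseteq(0,\frac12)$, then the same holds when $\Delta$ is an $\R$-divisor.
\end{enumerate}
\end{corA}

These results are reductions: the ACC conjecture and the termination of flips are not proved here. The dimension goes up in the process, so the known case of terminal threefolds does not give new cases of either. We also do not know whether the boundary can be removed from Theorem \ref{thm:B}(ii).

\medskip

The proofs start from an increasing sequence of minimal log discrepancies and modify the pairs three times. First, the ACC for log canonical thresholds lets us raise the coefficients to their limits $b$ without losing log canonicity. By convexity, we may then assume that all coefficients have the form $b-\frac1q$ with $b$ fixed and $q$ varying. Second, if a component $(f=0)$ of the boundary has coefficient $1-\frac p\ell-\frac1q$, we trade it for a finite quotient of the hypersurface
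$$u^q+y_1^\ell+\dots+y_p^\ell=f.$$
This does not change the minimal log discrepancy, and the dimension grows by $p$, independently of $q$. Third, we add pairs of variables on which the local group acts with opposite weights, and we move what remains of the boundary by terms of high order. The result is canonical, its minimal log discrepancy has changed by a bounded integer, and we pass to a terminal model. This gives the statement behind Theorems \ref{thm:A} and \ref{thm:B}.

\begin{thmA}\label{thm:E}
Let $\Gamma\subseteq[0,1]$ be a DCC set, and suppose that $\M(n,\Gamma)$ contains a strictly increasing sequence with limit $a\in(0,\infty]$.

Then there exist integers $N\geq1$ and $k\geq0$ and a finite set $\Phi\subseteq(0,\frac12)$ such that $\T(N,\Phi)$ contains a strictly increasing sequence with limit $a+k$. If $\overline\Gamma\subseteq\Q$, then one can take $\Phi=\emptyset$.
\end{thmA}

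\medskip

We now compare this with earlier work. The ACC conjecture is known for surfaces \cite{Ale93}, toric pairs \cite{Bor97,Amb06}, exceptional singularities \cite{HLS19} and terminal threefolds \cite{HLL22}, and on a fixed threefold \cite{Kaw24}. Further cases assume a fixed Gorenstein index or the boundedness of the pairs \cite{Nak16,CL26}.

Kawakita reduced the \emph{boundedness} of minimal log discrepancies to Gorenstein terminal singularities \cite{Kaw11}. For that problem one may pass to the index one cover, since this cannot decrease the invariant. The cover forgets the fractional part, however, and the fractional part is what matters for the ACC.

The closest result is due to Han and Liu \cite[Theorem 1.3]{HL22}. In a fixed dimension, they derive the termination of flips from the ACC and the lower semicontinuity for terminal pairs, together with the ACC for exceptionally non-canonical pairs. Both ACC hypotheses are for finite coefficient sets. Theorem \ref{thm:B} shows that the hypothesis on non-canonical pairs follows from the ACC for terminal pairs when all dimensions are allowed. Corollary \ref{cor:D}(i) also removes the boundary from the hypothesis.

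Several of our tools are familiar. Raising coefficients to their limits is a standard use of \cite{HMX14}, see for instance \cite{HLS19}. The hypersurface above is the one in the Thom--Sebastiani formula for log canonical thresholds \cite[\S8]{Kol97}, and opposite weights are well known from the classification of terminal threefold singularities \cite{Rei87}. What we add is a choice of group actions for which these constructions determine the minimal log discrepancy exactly.

\medskip

The same constructions realise individual values.

\begin{thmA}\label{thm:F}
For every $n$ and every finite set $\Gamma\subseteq[0,1)\cap\Q$ there is an integer $N$ with the following property. If $(X,\Delta)$ is a klt pair of dimension $n$ with coefficients in $\Gamma$ and $x\in X$ is a closed point, then there exist a $\Q$-factorial terminal variety $W$ of dimension at most $N$ and a closed point $x'\in W$ such that
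$$\mld(x',W,0)-\mld(x,X,\Delta)\in\Z_{\geq0}.$$
\end{thmA}

\section{Preliminaries}\label{sec:prelim}

Varieties are irreducible, quasi-projective and defined over $\C$. A \emph{pair} $(X,\Delta)$ consists of a normal variety $X$ and an effective $\R$-divisor $\Delta$ such that $K_X+\Delta$ is $\R$-Cartier. Our terminology for singularities is that of \cite{KM98}, except that $a(E,X,\Delta)$ denotes the \emph{log} discrepancy of a prime divisor $E$ over $X$. Thus $(X,\Delta)$ is canonical, respectively terminal, if $a(E,X,\Delta)\geq1$, respectively $a(E,X,\Delta)>1$, for every exceptional $E$.

\subsection{Minimal log discrepancies}

Let $(X,\Delta)$ be a log canonical pair and let $\eta\in X$ be a point of positive codimension. The \emph{minimal log discrepancy} $\mld(\eta,X,\Delta)$ is the minimum of $a(E,X,\Delta)$ over all prime divisors $E$ over $X$ with centre $\overline{\{\eta\}}$. By \cite[Proposition 2.1]{Amb99}, a general closed point $x\in\overline{\{\eta\}}$ satisfies
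\begin{equation}\label{eq:generic}
\mld(x,X,\Delta)=\mld(\eta,X,\Delta)+\dim\overline{\{\eta\}}.
\end{equation}
So nothing is lost by stating the ACC conjecture for closed points only.

\begin{lem}\label{lem:crepant}
Let $(X,\Delta)$ be a log canonical pair of dimension $n$ and let $x\in X$ be a closed point. Let $\pi\colon X'\to X$ be a projective birational morphism from a normal variety such that $\pi^*(K_X+\Delta)=K_{X'}+\Delta'$ with $\Delta'\geq0$. Then there is a closed point $x'\in X'$ such that
$$\mld(x',X',\Delta')-\mld(x,X,\Delta)\in\{0,\dots,n-1\}.$$
\end{lem}

\begin{proof}
Let $E$ compute $\mld(x,X,\Delta)$, and let $\eta$ be the generic point of its centre on $X'$. Every divisor with centre $\overline{\{\eta\}}$ on $X'$ has centre $x$ on $X$. Hence $\mld(\eta,X',\Delta')=\mld(x,X,\Delta)$, and we apply \eqref{eq:generic}.
\end{proof}

We use the lemma for two kinds of models. A log canonical pair has a \emph{dlt blowup}: a model as above which is $\Q$-factorial and dlt, and whose exceptional divisors have coefficient $1$ in $\Delta'$ \cite[Corollary 1.36]{Kol13}. A klt pair has a \emph{terminal model}: a model as above which is $\Q$-factorial and terminal, and which extracts precisely the exceptional divisors of log discrepancy at most $1$ \cite[Corollary 1.4.3]{BCHM}.

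We also need the following known results. The last two enter only in the proof of Corollary \ref{cor:D}.

\begin{thm}\label{thm:known}
Let $(X,\Delta)$ be a log canonical pair of dimension $n$.
\begin{enumerate}
\item[(i)] If $X$ is $\Q$-factorial, then the coefficients of the components of $\Delta$ through a given closed point add up to at most $n$ \cite[Theorem 18.22]{Kol92}.
\item[(ii)] Suppose that the coefficients of $\Delta$ lie in a DCC set $\Gamma$. Then the log canonical threshold with respect to $(X,\Delta)$ of any non-zero effective $\Q$-Cartier Weil divisor lies in an ACC set which depends only on $n$ and $\Gamma$ \cite[Theorem 1.1]{HMX14}.
\item[(iii)] The function $x\mapsto\mld(x,X,\Delta)$ is lower semicontinuous on the closed points of $X$ \cite[Theorem 1.1]{Lan26}.
\item[(iv)] Suppose that $X$ is projective. A sequence of $(K_X+\Delta)$-flips terminates if the minimal log discrepancies of the pairs in the sequence are lower semicontinuous and all lie in one ACC set \cite{Sho04}.
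\end{enumerate}
\end{thm}

\subsection{Valuations and forms}

Let $K$ be a finitely generated field of transcendence degree $n\geq1$ over $\C$. A \emph{divisorial valuation} of $K$ is a valuation $v=c\ord_E$, where $c\in\Q_{>0}$ and $E$ is a prime divisor on a normal model of $K$. Equivalently, $v$ is a non-trivial $\Q$-valued valuation over $\C$ whose residue field has transcendence degree $n-1$, see \cite[Chapter VI, \S14]{ZS60}. The restriction of a divisorial valuation to a subfield containing $\C$ is divisorial or trivial, and its extensions to a finite extension of $K$ are divisorial.

Given variables $\tau_1,\dots,\tau_k$ and rational numbers $\rho_1,\dots,\rho_k$, the formula
$$w\Big(\sum_\alpha a_\alpha\tau^\alpha\Big)=\min_\alpha\Big(v(a_\alpha)+\sum_l\alpha_l\rho_l\Big)$$
defines a valuation of $K(\tau_1,\dots,\tau_k)$, the \emph{Gauss extension} of $v$ with $w(\tau_l)=\rho_l$. It is divisorial if $v$ is.

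We compute log discrepancies with the weight function of a top form, cf.\ \cite{MN15}. For $0\neq\omega\in\Omega^n_{K/\C}$ and $v=c\ord_E$, put
$$\wt_v(\omega):=c\,(\ord_E\omega+1).$$
For the trivial valuation put $\wt_v(\omega):=0$. In both cases $\wt_v(\varphi\omega)=v(\varphi)+\wt_v(\omega)$ for $\varphi\in K^*$.

\begin{lem}\label{lem:weight}
Let $K\subseteq L$ be a finitely generated field extension with transcendence basis $\tau_1,\dots,\tau_k$. Let $w$ be a divisorial valuation of $L$, put $v:=w|_K$, and let $0\neq\omega\in\Omega^n_{K/\C}$. Then
$$\wt_w(\omega\wedge d\tau_1\wedge\dots\wedge d\tau_k)\geq\wt_v(\omega)+\sum_{l=1}^kw(\tau_l).$$
Equality holds if $v$ is non-trivial and $w$ restricts to a Gauss extension of $v$ on $K(\tau_1,\dots,\tau_k)$.
\end{lem}

\begin{proof}
Write $w=c\ord_F$. A non-zero top form $\bigwedge_l dh_l/h_l$ with $h_l\in L^*$ has at most a simple pole along $F$, so its weight is non-negative. Suppose moreover that $w(h_1)\neq0$, and that the other $h_l$ are units at $F$ with algebraically independent residues. Then the form has non-zero residue along $F$, so its weight is zero. The same remarks apply to divisorial valuations of $K$.

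Choose a transcendence basis $s_1,\dots,s_n$ of $K$. If $v$ is non-trivial, choose it so that $v(s_1)>0$ and $s_2,\dots,s_n$ are units with algebraically independent residues. Write $\omega=\varphi\bigwedge_i ds_i/s_i$. Then $\wt_v(\omega)=v(\varphi)$, and
$$\omega\wedge d\tau_1\wedge\dots\wedge d\tau_k=\varphi\,\tau_1\cdots\tau_k\,\sigma,\quad\text{where}\quad\sigma:=\bigwedge_i\frac{ds_i}{s_i}\wedge\bigwedge_l\frac{d\tau_l}{\tau_l}.$$
The inequality follows from $\wt_w(\sigma)\geq0$.

For the equality, choose integers $M>0$ and $e_l$ with $w(\tau_l^Ms_1^{e_l})=0$. Replacing each $\tau_l$ by $\tau_l^Ms_1^{e_l}$ multiplies $\sigma$ by $M^k$. For a Gauss extension, the residues of these $k$ functions are algebraically independent over the residue field of $v$. Hence $\wt_w(\sigma)=0$.
\end{proof}

\subsection{Charts}

It is convenient to work on a cover on which all relevant divisors are principal, and to keep track of the group.

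\begin{dfn}\label{dfn:chart}
A \emph{chart} $\Y$ of dimension $n\geq1$ with \emph{coefficients} $c_1,\dots,c_m\in\R_{\geq0}$ consists of:
\begin{enumerate}
\item[(a)] a normal affine variety $Y$ of dimension $n$ and a generator $\omega$ of its canonical sheaf,
\item[(b)] a finite abelian group $G$ which acts faithfully on $Y$ and fixes a closed point $o$,
\item[(c)] non-zero regular functions $f_1,\dots,f_m$ which vanish at $o$ and are eigenfunctions for $G$.
\end{enumerate}
We allow $m=0$. For a divisorial or trivial valuation $v$ with centre on $Y$, put
$$A_\Y(v):=\wt_v(\omega)-\sum_{j=1}^mc_jv(f_j).$$
The chart is \emph{klt} if $A_\Y(v)>0$ for all divisorial $v$ with centre on $Y$. A valuation of $\C(Y)$ is \emph{integral} if it is $\Z$-valued on $\C(Y)^G$. For a klt chart we define $\mld(\Y)$ as the infimum of $A_\Y(v)$ over all integral divisorial valuations $v$ with centre $o$.
\end{dfn}

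\begin{rem}\label{rem:quotient}
Let $\pi\colon Y\to X:=Y/G$ be the quotient map. By the Hurwitz formula there is a unique pair $(X,\Delta)$ with
$$K_Y+\sum c_j\ddiv f_j=\pi^*(K_X+\Delta).$$
We call it the \emph{quotient pair} of $\Y$. If $E$ is a prime divisor over $X$ and $v$ is an extension of $\ord_E$ to $\C(Y)$, then $a(E,X,\Delta)=A_\Y(v)$, see the proof of \cite[Proposition 5.20]{KM98}.

The integral divisorial valuations are the positive integer multiples of such extensions, and $o$ is the only point over $\pi(o)$. Therefore $\Y$ is klt if and only if $(X,\Delta)$ is klt, and in that case
$$\mld(\Y)=\mld(\pi(o),X,\Delta).$$
In particular, the infimum defining $\mld(\Y)$ is attained, by a valuation whose value group on $\C(X)$ is $\Z$.
\end{rem}

\begin{lem}\label{lem:chart}
Let $(X,\Delta)$ be a $\Q$-factorial klt pair of dimension $n$ and let $x\in X$ be a closed point. Assume that $\Delta=\sum_{j=1}^mc_jD_j$, where the $D_j$ are distinct prime divisors through $x$.
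\begin{enumerate}
\item[(i)] There is a klt chart $\Y$ of dimension $n$ with coefficients $c_1,\dots,c_m$ such that $\mld(\Y)=\mld(x,X,\Delta)$.
\item[(ii)] If all $c_j$ lie in $\mathcal S$, then there is a klt chart $\Y$ of dimension $n$ with no coefficients such that $\mld(\Y)=\mld(x,X,\Delta)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), let $\Lambda$ be the finite subgroup of the class group of $\OO_{X,x}$ generated by $K_X$ and the $D_j$. Write it as a direct sum of cyclic groups generated by divisors $L_l$ of orders $r_l$. After shrinking $X$ to an affine neighbourhood of $x$, each $r_lL_l$ is principal, and $K_X$ and the $D_j$ are linearly equivalent to integral combinations of the $L_l$. Trivialisations of the $r_lL_l$ define a finite cover
$$\pi\colon Y:=\Spec_X\bigoplus_{0\leq\alpha_l<r_l}\OO_X\Big(\sum_l\alpha_lL_l\Big)\longrightarrow X$$
with group $G:=\Hom(\Lambda,\C^*)$. It is $S_2$ and \'etale over the smooth locus of $X$, hence normal.

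A homogeneous function of non-zero degree has a power which lies in the maximal ideal of $x$, because its degree is a non-trivial local class. So there is only one point $o$ over $x$, and consequently $Y$ is irreducible. Each $\pi^*L_l$ is the divisor of a homogeneous rational function. Thus $K_Y=\pi^*K_X$ is principal, and $\pi^*D_j=\ddiv f_j$ for an eigenfunction $f_j$. This chart has quotient pair $(X,\Delta)$, and Remark \ref{rem:quotient} gives (i).

For (ii), write $c_j=1-\frac1{q_j}$, let $\chi_j$ be the character of $f_j$, and put
\begin{align*}
Y_1&:=\{u_j^{q_j}=f_j\text{ for all }j\}\subseteq Y\times\A^m,\\
G_1&:=\{(g,\zeta_1,\dots,\zeta_m)\in G\times(\C^*)^m\mid\zeta_j^{q_j}=\chi_j(g)\text{ for all }j\}.
\end{align*}
The scheme $Y_1$ is finite and flat over $Y$, and the divisor $\ddiv(f_1\cdots f_m)$ is reduced. Hence $Y_1$ is normal. It is irreducible since it has only one point over $o$. The form $\omega/\prod u_j^{q_j-1}$ generates its canonical sheaf. With the diagonal action of $G_1$ we obtain a chart with no coefficients, and its quotient pair is again $(X,\Delta)$ by the Hurwitz formula.
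\end{proof}

\section{On raising the dimension}\label{sec:core}

This section contains the three modifications described in the introduction. Theorem \ref{thm:absorb} removes a rational part of a coefficient, and Theorem \ref{thm:terminal} produces a terminal pair. Lemma \ref{lem:coefficients} brings an arbitrary sequence of pairs into a shape to which both apply in a fixed dimension. We then deduce Theorem \ref{thm:E}.

\begin{thm}\label{thm:absorb}
Let $\Y$ be a klt chart of dimension $n$ with coefficients $c_1,\dots,c_m$. Let $p,\ell,q$ be positive integers such that the number
$$\beta:=1-\frac p\ell-\frac1q$$
satisfies $0\leq\beta\leq c_1$. Then there is a klt chart $\Y'$ of dimension $n+p$ with coefficients $c_1-\beta,c_2,\dots,c_m$ such that $\mld(\Y')=\mld(\Y)$.
\end{thm}

\begin{proof}
We use the notation of Definition \ref{dfn:chart}. Put $K:=\C(Y)$ and $f:=f_1$, and let $\chi$ be the character of $f$.

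\medskip

\emph{Step 1.} We construct $\Y'$. Put $d_0:=q$ and $d_1=\dots=d_p:=\ell$, and let
$$Y':=\{y_0^{d_0}+y_1^{d_1}+\dots+y_p^{d_p}=f\}\subseteq Y\times\A^{p+1},\qquad o':=(o,0).$$
Forgetting $y_0$ makes $Y'$ finite and flat of degree $q$ over $Y\times\A^p$, so $Y'$ is $S_2$. It is smooth at every point which lies over the smooth locus of $Y$ and at which some $y_k$ is non-zero. The remaining points form a set of codimension at least two, since $p\geq1$. Hence $Y'$ is normal. It is irreducible because $o'$ is the only point over $(o,0)\in Y\times\A^p$.

Differentiating the equation shows that the forms
\begin{equation}\label{eq:form}
\frac{1}{d_ky_k^{d_k-1}}\,\omega\wedge\bigwedge_{l\neq k}dy_l,\qquad 0\leq k\leq p,
\end{equation}
agree up to sign. Let $\omega'$ be one of them. Over the smooth locus of $Y$, the $k$-th form is regular and nowhere zero where $y_k\neq0$. Hence $\omega'$ generates the canonical sheaf of $Y'$.

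The finite abelian group
$$G':=\{(g,\zeta,\xi)\in G\times\C^*\times\C^*\mid\zeta^q=\xi^\ell=\chi(g)\}$$
acts faithfully on $Y'$: the element $(g,\zeta,\xi)$ acts by $g$ on $Y$, multiplies $y_0$ by $\zeta$, and multiplies $y_1,\dots,y_p$ by $\xi$. It fixes $o'$ and surjects onto $G$. Together with the pullbacks of the $f_j$ and the coefficients $c_1-\beta,c_2,\dots,c_m$, this defines a chart $\Y'$.

\medskip

\emph{Step 2.} We show that $\Y'$ is klt and that $\mld(\Y')\geq\mld(\Y)$.

Let $w$ be a divisorial valuation with centre on $Y'$ and put $v:=w|_K$. Choose $k$ such that $\nu:=d_kw(y_k)$ is minimal. The equation of $Y'$ gives $\nu\leq v(f)$, and we have $w(y_l)\geq\nu/d_l$ for all $l$. Applying Lemma \ref{lem:weight} to the $k$-th form in \eqref{eq:form}, we get
$$\wt_w(\omega')\geq\wt_v(\omega)+\sum_{l=0}^pw(y_l)-\nu\geq\wt_v(\omega)-\beta\nu\geq\wt_v(\omega)-\beta v(f).$$
Therefore
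\begin{equation}\label{eq:lower1}
A_{\Y'}(w)\geq A_\Y(v).
\end{equation}
If $v$ is non-trivial, then the right-hand side is positive. If $v$ is trivial, then the centre of $w$ dominates $Y$. At its generic point $Y'$ is smooth and the $f_j$ are units, so again $A_{\Y'}(w)>0$. Thus $\Y'$ is klt.

If $w$ is integral with centre $o'$, then $v$ is integral with centre $o$. So \eqref{eq:lower1} gives $\mld(\Y')\geq\mld(\Y)$.

\medskip

\emph{Step 3.} We prove the opposite inequality.

Let $v$ compute $\mld(\Y)$ and put $\mu:=v(f)>0$. Take the Gauss extension of $v$ to $K(y_1,\dots,y_p)$ in which every $y_l$ has value $\mu/\ell$, and extend it to a valuation $w$ of $\C(Y')$. The polynomial $f-y_1^\ell-\dots-y_p^\ell$ has value $\mu$, so $w(y_0)=\mu/q$. Hence $w$ has centre $o'$. The equality case of Lemma \ref{lem:weight}, applied to \eqref{eq:form} with $k=0$, gives
$$\wt_w(\omega')=\wt_v(\omega)+\frac{p\mu}{\ell}-\frac{(q-1)\mu}{q}=\wt_v(\omega)-\beta\mu.$$
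Thus $A_{\Y'}(w)=\mld(\Y)$, and it remains to check that $w$ is integral.

A $G'$-invariant rational function is fixed by all elements $(1,\zeta,1)\in G'$, so it lies in $K(y_1,\dots,y_p)$. Multiplying its numerator and denominator by the conjugates of the denominator, we write it as a quotient of two invariant polynomials over $K$. Each non-zero term $a_\alpha y^\alpha$ of an invariant polynomial is itself invariant. The elements $(1,1,\xi)\in G'$ show that $\ell$ divides the total degree $|\alpha|$. Since $G'$ surjects onto $G$, the function $a_\alpha f^{|\alpha|/\ell}$ is then $G$-invariant. Hence
$$w(a_\alpha y^\alpha)=v\big(a_\alpha f^{|\alpha|/\ell}\big)\in\Z.$$
The value of a polynomial is the minimum of the values of its terms, so $w$ is integral.
\end{proof}

\begin{rem}
Take $Y=\A^1$ with coordinate $f$, the trivial group and $c_1=\beta$. Then $Y'=\A^{p+1}$ and $G'=\mu_q\times\mu_\ell$. The minimum is attained by the monomial valuation with weights $(\frac1q,\frac1\ell,\dots,\frac1\ell)$, whose log discrepancy is $1-\beta$. The role of the group is to make this valuation integral.
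\end{rem}

\begin{thm}\label{thm:terminal}
Let $\Y$ be a klt chart of dimension $n$ with coefficients $c_1,\dots,c_m\in(0,\frac12)$, and put $N:=n+2m+2$. Then there is an integer $k$ with $0\leq k\leq2N$ such that
$$\mld(\Y)+k\in\T\big(N,\{c_1,\dots,c_m\}\big).$$
\end{thm}

\begin{proof}
Put $K:=\C(Y)$. Fix a valuation $v_0$ which computes $\mld(\Y)$. Its value group on $K^G$ is $\Z$.

\medskip

\emph{Step 1.} We shrink the group.

Every character $\chi\in\widehat G$ has an eigenfunction $\varphi\in K^*$, unique up to a factor in $K^G$. So $\theta(\chi):=v_0(\varphi)$ defines a homomorphism
$$\theta\colon\widehat G\to\Q/\Z.$$
We claim that we may assume that $\theta$ is injective.

Let $H\subseteq G$ be the common kernel of the characters in $\ker\theta$. The field $K^H$ is generated over $K^G$ by eigenfunctions with characters in $\ker\theta$. We may choose them to have value $0$, so that they are roots of units of $v_0|_{K^G}$. The residue characteristic is zero, hence $v_0$ is unramified in $K^H/K^G$. This means that $v_0$ is integral for $H$. Conversely, every valuation which is integral for $H$ is integral for $G$. So replacing $G$ by $H$ does not change $\mld(\Y)$. Since $\widehat H=\widehat G/\ker\theta$, the claim follows.

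In particular, $G$ is now cyclic. Let $\chi_0$ be a generator of $\widehat G$, and for $1\leq j\leq m$ let $\chi_j$ be the character of $f_j$.

\medskip

\emph{Step 2.} We construct a chart $\Y'$ of dimension $N$ and bound its log discrepancies from below.

Let $Y':=Y\times\A^{2m+2}$, with coordinates $z_j,z_j'$ for $0\leq j\leq m$ on the second factor, and put $o':=(o,0)$. Let $G$ act on $z_j$ by $\chi_j$ and on $z_j'$ by $\chi_j^{-1}$. Fix a positive integer $e$ larger than all $v_0(f_j)$, and put
$$\omega':=\omega\wedge\bigwedge_{j=0}^m(dz_j\wedge dz_j'),\qquad t:=z_0z_0',\qquad F_j:=f_j+z_jt^e\quad(1\leq j\leq m).$$
The function $t$ is invariant, so $F_j$ is an eigenfunction with character $\chi_j$. These data, with coefficient $c_j$ attached to $F_j$, form a chart $\Y'$.

Let $w$ be a divisorial valuation with centre on $Y'$ and put $v:=w|_K$. We claim that
\begin{equation}\label{eq:lower2}
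A_{\Y'}(w)\geq A_\Y(v)+\sum_{j=0}^mw(z_jz_j').
\end{equation}
For $1\leq j\leq m$ define
$$\tau_j:=\begin{cases}z_j&\text{if }w(F_j)\leq v(f_j),\\ F_j/t^e=z_j+f_j/t^e&\text{if }w(F_j)>v(f_j).\end{cases}$$
In the second case $w(z_jt^e)=v(f_j)$, and hence $w(\tau_j)=w(z_j)+w(F_j)-v(f_j)$. Since $0\leq c_j\leq1$, in both cases we have
\begin{equation}\label{eq:tau}
w(\tau_j)-c_jw(F_j)\geq w(z_j)-c_jv(f_j).
\end{equation}
The form $\omega'$ does not change if we replace $z_j$ by $\tau_j$, because $f_j/t^e$ lies in $K(z_0,z_0')$. Apply Lemma \ref{lem:weight} to the transcendence basis formed by $z_0$, the $\tau_j$ and all the $z_j'$. Together with \eqref{eq:tau}, this gives \eqref{eq:lower2}.

\medskip

\emph{Step 3.} We show that the quotient pair $(X',\Delta')$ of $\Y'$ is canonical and that $\Delta'$ has coefficients $c_1,\dots,c_m$. In particular, $\Y'$ is klt.

On the open set $U:=\{t\neq0\}\subseteq Y'$ we may use $F_j$ as a coordinate in place of $z_j$ for all $1\leq j\leq m$. No $F_j$ vanishes on a component of $Y'\setminus U$. Hence the $\ddiv F_j$ are distinct prime divisors. As $\chi_0$ is faithful, $G$ acts freely outside the set $\{z_0=z_0'=0\}$, which has codimension two. This proves the assertion on the coefficients.

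Let $E$ be an exceptional divisor over $X'$. Let $w$ be an extension of $\ord_E$ to $\C(Y')$ and put $v:=w|_K$. We have to show that $A_{\Y'}(w)\geq1$. The number $w(t)$ is a non-negative integer. If it is positive, then we are done by \eqref{eq:lower2}.

Suppose that $w(t)=0$. Then the centre of $w$ meets $U$, where the quotient map is \'etale. So $w=\ord_F$ for a divisor $F$ which is exceptional over $U$. Apply Lemma \ref{lem:weight} as in Step 2, this time with $\tau_j=F_j/t^e$ for every $j$. We obtain
$$A_{\Y'}(w)\geq\wt_v(\omega)+\sum_{j=1}^m(1-c_j)w(F_j)\geq\wt_v(\omega).$$
If $v$ is non-trivial, then $\wt_v(\omega)$ is an integer because $v$ is $\Z$-valued, and $\wt_v(\omega)\geq A_\Y(v)>0$. Hence $A_{\Y'}(w)\geq1$. If $v$ is trivial, then the centre of $w$ meets the part of $U$ which lies over the smooth locus of $Y$. There the pair $(U,\sum c_j\ddiv F_j)$ is log smooth with coefficients less than $\frac12$, so it is canonical by \cite[Corollary 2.31]{KM98}.

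\medskip

\emph{Step 4.} We compute $\mld(\Y')$. For $0\leq j\leq m$, put $\kappa_j:=1$ if $\chi_j$ is non-trivial and $\kappa_j:=2$ otherwise. We claim that
\begin{equation}\label{eq:shift}
\mld(\Y')=\mld(\Y)+\sum_{j=0}^m\kappa_j.
\end{equation}

Let $w$ be an integral divisorial valuation with centre $o'$. Then $w|_K$ is integral with centre $o$. The function $z_jz_j'$ is invariant, and if $\chi_j$ is trivial, then so are both of its factors. Thus $w(z_jz_j')\geq\kappa_j$, and \eqref{eq:lower2} gives one inequality in \eqref{eq:shift}.

For the other, let $w$ be the Gauss extension of $v_0$ for which $w(z_j)$ and $w(z_j')$ are the representatives in $(0,1]$ of $\theta(\chi_j)$ and $-\theta(\chi_j)$, respectively. It has centre $o'$. Since $\theta$ is injective, we have $w(z_jz_j')=\kappa_j$. If a non-zero term $a\prod z_j^{\alpha_j}(z_j')^{\alpha_j'}$ with $a\in K$ is invariant, then
$$v_0(a)\equiv\sum_j(\alpha_j'-\alpha_j)\,\theta(\chi_j)\pmod\Z,$$
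so its value is an integer. As in Step 3 of the proof of Theorem \ref{thm:absorb}, it follows that $w$ is integral. By the choice of $e$ we have $w(F_j)=v_0(f_j)$. The equality case of Lemma \ref{lem:weight} now gives $A_{\Y'}(w)=A_\Y(v_0)+\sum\kappa_j$, which proves \eqref{eq:shift}.

\medskip

Finally, take a terminal model of $(X',\Delta')$. By Step 3 its exceptional divisors have coefficient zero, so its boundary still has coefficients $c_1,\dots,c_m$. Since $\sum\kappa_j\leq N$, the theorem follows from \eqref{eq:shift}, Remark \ref{rem:quotient} and Lemma \ref{lem:crepant}.
\end{proof}

In Theorem \ref{thm:absorb} the dimension depends on $p$ but not on $q$. The next lemma shows that, for the purposes of the ACC, any approach of the coefficients to their limits can be replaced by one in which only $q$ varies.

\begin{lem}\label{lem:coefficients}
Let $\Gamma\subseteq[0,1]$ be a DCC set, and suppose that $\M(n,\Gamma)$ contains a strictly increasing sequence with limit $a\in(0,\infty]$. Then there exist integers $k,m\geq0$, positive numbers $b_1,\dots,b_m\in\overline\Gamma\cup\{1\}$, and $\Q$-factorial klt pairs $(X_i,\Theta_i)$ of dimension $n$ with closed points $x_i\in X_i$, such that:
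\begin{enumerate}
\item[(i)] $\Theta_i=\sum_{j=1}^m\big(b_j-\frac1{q_{ij}}\big)D_{ij}$, where $D_{i1},\dots,D_{im}$ are distinct prime divisors through $x_i$, and the $q_{ij}$ are positive integers which tend to infinity with $i$,
\item[(ii)] the sequence $\mld(x_i,X_i,\Theta_i)$ is strictly increasing with limit $a+k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $a_i=\mld(x_i,X_i,\Delta_i)$ be the given sequence. Throughout the proof we pass to subsequences and shrink $X_i$ around $x_i$ as needed.

\medskip

\emph{Step 1.} Take dlt blowups and apply Lemma \ref{lem:crepant}. After adding $1$ to $\Gamma$ and adding a fixed integer $k\geq0$ to $a$ and to all $a_i$, we may assume that each $X_i$ is $\Q$-factorial and klt. We may also assume that all components of $\Delta_i$ pass through $x_i$.

The positive elements of $\Gamma$ have a minimum, so the number of these components is bounded by Theorem \ref{thm:known}(i). Thus we may write $\Delta_i=\sum_{j=1}^mb_{ij}D_{ij}$ with $m$ fixed. If $m=0$, then we are done. Otherwise we may assume that for each $j$ the sequence $b_{ij}$ is non-decreasing, with limit $b_j>0$. Put $B_i:=\sum_jb_jD_{ij}$.

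\medskip

\emph{Step 2.} We show that $(X_i,B_i)$ is log canonical near $x_i$ for $i\gg0$.

We raise one coefficient at a time. Put
$$\Delta_i^{(l)}:=\sum_{j<l}b_jD_{ij}+\sum_{j>l}b_{ij}D_{ij},$$
and assume that $(X_i,\Delta_i^{(l)}+b_{il}D_{il})$ is log canonical near $x_i$ for $i\gg0$. This holds for $l=1$. Let $t_i\geq b_{il}$ be the log canonical threshold at $x_i$ of $D_{il}$ with respect to $(X_i,\Delta_i^{(l)})$. The set $\overline\Gamma$ satisfies the DCC, so the $t_i$ lie in an ACC set by Theorem \ref{thm:known}(ii). If $t_i<b_l$ for infinitely many $i$, then these $t_i$ converge to $b_l$ from below, which is impossible. Hence $t_i\geq b_l$ for $i\gg0$, and we conclude by induction on $l$.

\medskip

\emph{Step 3.} Choose real numbers $0<b_{ij}'<b_{ij}$ with $b_{ij}-b_{ij}'<\frac1i$, and put
$$\Delta_i':=\sum_jb_{ij}'D_{ij},\qquad a_i':=\mld(x_i,X_i,\Delta_i').$$
Then $a_i'\geq a_i$. Evaluating on a divisor which computes $a_i$, we see that $a_i'<a_{i+1}$ if the $b_{ij}'$ are close enough to the $b_{ij}$. We choose them in this way. Define
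$$\varepsilon_{ij}:=b_j-b_{ij}'>0,\qquad q_{ij}:=\lceil1/\varepsilon_{ij}\rceil,\qquad\lambda_i:=\frac1{1+\max_j\varepsilon_{ij}},$$
and let $\Theta_i$ be as in (i). We have $\varepsilon_{ij}\to0$, so $q_{ij}\to\infty$ and $\lambda_i\to1$. Moreover $\lambda_i\varepsilon_{ij}\leq1/q_{ij}\leq\varepsilon_{ij}$, that is,
$$\Delta_i'\leq\Theta_i\leq\lambda_i\Delta_i'+(1-\lambda_i)B_i.$$
Log discrepancies are affine functions of the boundary, and those of $(X_i,B_i)$ are non-negative by Step 2. Therefore
$$\lambda_ia_i'\leq\mld(x_i,X_i,\Theta_i)\leq a_i'<a.$$
So the numbers $\mld(x_i,X_i,\Theta_i)$ are smaller than $a$ and tend to $a$, and a subsequence is strictly increasing.

Finally, each coefficient of $\Theta_i$ is strictly smaller than the corresponding coefficient of $B_i$. Since $X_i$ is klt and $(X_i,B_i)$ is log canonical, the pair $(X_i,\Theta_i)$ is klt.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:E}]
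Take the numbers $b_j$ and the pairs $(X_i,\Theta_i)$ from Lemma \ref{lem:coefficients}. By Lemma \ref{lem:chart}(i) there are klt charts $\Y_i$ of dimension $n$ with coefficients $b_j-\frac1{q_{ij}}$ such that $\mld(\Y_i)=\mld(x_i,X_i,\Theta_i)$.

If $b_j$ is rational, put $r_j:=b_j$. Otherwise choose a rational number $r_j\in(0,b_j)$ with $b_j-r_j<\frac12$. Let $m'$ be the number of indices $j$ for which $b_j$ is irrational, and put
$$\Phi:=\{b_j-r_j\mid b_j\notin\Q\}\subseteq\big(0,\tfrac12\big).$$
This set is empty if $\overline\Gamma\subseteq\Q$.

Put $\beta_{ij}:=r_j-\frac1{q_{ij}}$, which is positive for $i\gg0$. If $r_j<1$, write $1-r_j=p_j/\ell_j$ with positive integers $p_j$ and $\ell_j$. If $r_j=1$, put $p_j:=1$. In these two cases we have, respectively,
$$\beta_{ij}=1-\frac{p_j}{\ell_j}-\frac1{q_{ij}}\qquad\text{and}\qquad\beta_{ij}=1-\frac{p_j}{2q_{ij}}-\frac1{2q_{ij}}.$$
Apply Theorem \ref{thm:absorb} once for each $j$, and then discard the functions whose coefficient has become zero. We obtain klt charts $\Y_i'$ of dimension $n+\sum p_j$ with $m'$ coefficients, all in $\Phi$, such that $\mld(\Y_i')=\mld(\Y_i)$.

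The integer $N:=n+\sum p_j+2m'+2$ does not depend on $i$. By Theorem \ref{thm:terminal} there are integers $0\leq k_i\leq2N$ with
$$\mld(x_i,X_i,\Theta_i)+k_i\in\T(N,\Phi).$$
A subsequence on which $k_i$ is constant has the required properties.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

The other statements from the introduction now follow quickly.

\begin{proof}[Proof of Theorem \ref{thm:A}]
If $\M(n,\Gamma)$ contained a strictly increasing sequence, then so would $\T(N)$ for some $N$, by Theorem \ref{thm:E}. This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Statement (ii) is a special case of (i), and the converse follows from Theorem \ref{thm:E}.
\end{proof}

For standard coefficients Theorem \ref{thm:absorb} is not needed, which explains the better bound on the dimension.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Suppose that $a_i=\mld(x_i,X_i,\Delta_i)$ is a strictly increasing sequence in $\M(n,\mathcal S)$. By Lemma \ref{lem:crepant}, after passing to dlt blowups and to a subsequence, we may assume that the pairs are $\Q$-factorial and dlt. We may also assume that all components of $\Delta_i$ pass through $x_i$.

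Put $\Theta_i:=\Delta_i-\frac1{q_i}\lfloor\Delta_i\rfloor$, where $q_i$ is an integer so large that
$$a_i\leq\mld(x_i,X_i,\Theta_i)<a_{i+1}.$$
The pairs $(X_i,\Theta_i)$ are klt with coefficients in $\mathcal S$. By Lemma \ref{lem:chart}(ii) and by Theorem \ref{thm:terminal} with $m=0$, there are integers $0\leq k_i\leq2n+4$ with $\mld(x_i,X_i,\Theta_i)+k_i\in\T(n+2)$. A subsequence on which $k_i$ is constant contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
Put $n:=\dim X$, and let $\Gamma$ be the finite set of coefficients of $\Delta$. The set $\M(n,\Gamma)$ satisfies the ACC, by Theorem \ref{thm:E} in case (i) and by Theorem \ref{thm:B} in case (ii). Flips do not change the coefficients of the boundary. So by \eqref{eq:generic}, all minimal log discrepancies of the pairs in a sequence of $(K_X+\Delta)$-flips lie in the ACC set $\bigcup_{d=0}^{n-1}\big(\M(n,\Gamma)-d\big)$. Now apply Theorem \ref{thm:known}(iii) and (iv).
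\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:F}]
A dlt blowup of a klt pair extracts no divisors. By Lemma \ref{lem:crepant} we may therefore assume that $X$ is $\Q$-factorial, and we shrink $X$ so that all components of $\Delta$ pass through $x$. Their number is bounded in terms of $n$ and $\Gamma$ by Theorem \ref{thm:known}(i). Let $\Y$ be the chart given by Lemma \ref{lem:chart}(i).

For each $b\in\Gamma$, fix positive integers $s$ and $d$ with $1-b=s/d$. Then
$$b=1-\frac{2s-1}{2d}-\frac1{2d}.$$
Hence Theorem \ref{thm:absorb} removes the coefficients of $\Y$ one after another. The minimal log discrepancy does not change, and the dimension stays bounded in terms of $n$ and $\Gamma$. Theorem \ref{thm:terminal} with $m=0$ completes the proof.
\end{proof}

\end{document}
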